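\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amssymb}

\title[Minimal Lagrangians and quasi-Fuchsian space]{Minimal Lagrangian Surfaces in $\mathbb{CH}^2$ and the Components of Complex Hyperbolic Quasi-Fuchsian Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\RH}{\mathbb{RH}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
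\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\g}[2]{\langle{#1},{#2}\rangle}
\newcommand{\bz}{{\bar z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every complex hyperbolic quasi-Fuchsian representation in the connected component of the $\R$-Fuchsian representations has exactly one equivariant minimal Lagrangian surface in $\CH^2$, and that this surface has no branch points. This identifies the whole component with a domain in a holomorphic vector bundle over Teichm\"uller space. The proof attaches a degree to each component of quasi-Fuchsian space with zero Toledo invariant, and shows that a surface with $b$ branch points forces the degree to be at least $2^b$. Neither existence nor uniqueness extends to all such components: the degree can be zero in every genus $g\ge4$, and it can be arbitrarily large when the genus is large.
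\end{abstract}
\maketitle

\section{Introduction.}

A minimal Lagrangian surface in the complex hyperbolic plane $\CH^2$ is determined by its metric $2s^2|dz|^2$ and a holomorphic cubic differential $U=Q\,dz^3$, subject to
\begin{equation}\label{eq:toda}
\frac{\partial^2}{\partial z\partial\bz}\log(s^2)=|Q|^2s^{-4}+s^2 .
\end{equation}
When these data live on a closed oriented surface $S$ of genus $g\ge2$, the immersion is equivariant for a representation of $\Gamma=\pi_1S$ with zero Toledo invariant. The case $U=0$ gives the $\R$-Fuchsian representations. By solving \eqref{eq:toda} for small $U$, Loftin and McIntosh \cite[Theorem 1.1]{LM13} showed that minimal Lagrangian surfaces parameterise a neighbourhood of the $\R$-Fuchsian locus, and that this neighbourhood consists of \emph{quasi-Fuchsian} (faithful and convex cocompact) representations. They asked how far the parameterisation extends, and suggested that a distant quasi-Fuchsian representation might have several minimal Lagrangian surfaces. We address both points here.

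The differential $U$ is not a good global parameter, since \eqref{eq:toda} can have more than one solution \cite{HLL}. The right substitute was found in \cite[Theorem 1.1]{LM19}: equivariant minimal Lagrangian immersions correspond bijectively to pairs $(\Sigma,\xi)$, where $\Sigma$ is a marked conformal structure on $S$ and $\xi\in H^1(\Sigma,K^{-2})$. Up to a constant factor, $\xi$ is the Dolbeault class of $\bar Qs^{-4}$. These pairs form a holomorphic vector bundle $\caE$ of rank $5g-5$ over Teichm\"uller space.

Let $\caQ\subset\Hom(\Gamma,PU(2,1))/PU(2,1)$ be the space of quasi-Fuchsian representations with zero Toledo invariant, and let $\caQ_0$ be the connected component containing the $\R$-Fuchsian locus. Our main result is proved in Section \ref{sec:rep}.

\begin{thm}\label{thm:main}
Let $S$ be a closed oriented surface of genus $g\ge2$.
\begin{itemize}
\item Every $\rho\in\caQ_0$ has exactly one equivariant, possibly branched, minimal Lagrangian surface. This surface has no branch points.
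\item The resulting map $\rho\mapsto(\Sigma,\xi)$ is a diffeomorphism from $\caQ_0$ onto an open neighbourhood $\caW$ of the zero section of $\caE$. In particular $\caQ_0$ has a complex structure invariant under the mapping class group, and a holomorphic submersion onto Teichm\"uller space.
\item Every fibre of $\caW$ contains surfaces with $\max\|U\|>\frac12$, the norm being that of the induced metric.
\end{itemize}
The same holds for representations into $SU(2,1)$.
\end{thm}

One would like the first statement to hold on all of $\caQ$. The next two theorems say what is true instead.

\begin{thm}\label{thm:degree}
To each component $\caC$ of $\caQ$ there corresponds an integer $d(\caC)\ge0$ with the following properties.
\begin{enumerate}
\item Each $\rho\in\caC$ has at most $d(\caC)$ equivariant minimal Lagrangian immersions, with equality on a dense open subset of $\caC$.
\item If $d(\caC)>0$, each $\rho\in\caC$ has a possibly branched minimal Lagrangian surface.
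\item If some $\rho\in\caC$ has a minimal Lagrangian surface with $b\ge0$ branch points, counted with multiplicity, then $d(\caC)\ge2^b$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:examples}
\begin{enumerate}
\item For every $g\ge4$ there is a component of $\caQ$ with $d(\caC)=0$.
\item Given $N$, for every sufficiently large $g$ there is a component of $\caQ$ with $d(\caC)\ge N$.
\end{enumerate}
\end{thm}

Let us compare these statements with earlier work.

First, the best previous uniqueness theorem is that of \cite[\S4]{LM19}. It says, in our normalisation, that a minimal Lagrangian immersion with $\|U\|<\frac12$ is the only minimal immersion with its holonomy. Such representations are called almost $\R$-Fuchsian. Theorem \ref{thm:main} needs no curvature bound, and its last item shows that it covers strictly more representations. For general $\rho\in\caQ$, Goldman and Wentworth \cite{GW} obtain a branched minimal surface, which need not be Lagrangian. Biswas, Guin and Kumar \cite{BGK} recently showed that branching occurs only in codimension two, and that a generic $\rho\in\caQ$ has finitely many minimal surfaces.

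Second, the local theory of immersed surfaces is known. They are strictly stable \cite{Oh}, and so persist under deformation. That holonomy is a local diffeomorphism on $\caE$ also follows from McIntosh \cite{McI} and Collier, Toulisse and Wentworth \cite[Theorem G]{CTW}. The continuity method for minimal Lagrangian surfaces is due to Lee \cite{Lee}, in compact K\"ahler--Einstein surfaces, and she identified branch points as its main difficulty. Our new observation is that at a generic branched surface the holonomy map behaves like $r\mapsto r^2$ in one complex variable for each branch point. A branch point therefore forces nearby representations to have several surfaces, and this cannot happen over a component where the degree is one.

Two limitations should be stated. Our uniqueness is among minimal \emph{Lagrangian} surfaces. Also, we prove that the surface is immersed, and we do not decide whether it is embedded for every $\rho\in\caQ_0$. The normal projection of \cite{LM13} does not extend to all of $\caQ_0$, because the normal exponential map has critical points as soon as $\max\|U\|>\frac12$ \cite[Theorem 7.1]{LM13}.

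\medskip\noindent
\textbf{Notation.} On $\C^3$ we use the form $\g uv=u_1\bar v_1+u_2\bar v_2-u_3\bar v_3$, and $\C^2$ is the span of the first two basis vectors. The quadric $S_-=\{\g uu=-1\}$ is a circle bundle over $\CH^2$, whose sectional curvatures lie in $[-4,-1]$ and whose K\"ahler form is $\omega$. We write $\fg=\mathfrak{su}(2,1)$, and $M_0$ for the trace-free part of a matrix $M$. The universal cover of $S$ is $\caD$.

\section{Branched minimal Lagrangian surfaces in $\CH^2$.}\label{sec:surfaces}

By a \emph{minimal Lagrangian surface} we mean a triple $(\Sigma,\rho,\varphi)$. Here $\Sigma$ is $S$ with a complex structure, $\rho:\Gamma\to PU(2,1)$ is a representation, and $\varphi:\caD\to\CH^2$ is a nonconstant, $\rho$-equivariant, weakly conformal harmonic map with $\varphi^*\omega=0$. We identify triples that differ by an element of $PU(2,1)$ or by a diffeomorphism of $S$ isotopic to the identity. Let $\caM$ be the set of classes, with the topology of smooth convergence, and let $\caM^\circ$ be the open subset of immersions. The holonomy map is $\chi[\Sigma,\rho,\varphi]=[\rho]$.

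\subsection{The normalised lift.}
By \cite[\S3]{LM13}, $\varphi$ has a lift $f:\caD\to S_-$, unique up to a constant factor, with
\begin{equation}\label{eq:lift}
\g{df}{f}=0,\qquad \g{f_z}{f_\bz}=0,\qquad |f_z|=|f_\bz|=s,\qquad f_{z\bz}=s^2f.
\end{equation}
Moreover $s^{-2}\det(f_z,f_\bz,f)$ is a constant of modulus one away from the branch points, which are isolated. We normalise $f$ by
\begin{equation}\label{eq:norm}
\det(f_z,f_\bz,f)=s^2.
\end{equation}
This fixes $f$ up to a cube root of unity. Hence $f$ is equivariant for exactly one lift of $\rho$ to $SU(2,1)$, which we also call $\rho$.

The Legendrian frame $(f_z/s,f_\bz/s,f)$ of \cite{LM13} is singular at branch points. We use instead any smooth equivariant $F:\caD\to SU(2,1)$ with last column $f$; one exists because $SU(2)$-bundles over $S$ are trivial. Then
\[
\alpha=F^{-1}dF=\begin{pmatrix}A&\theta\\ \theta^*&0\end{pmatrix},
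\]
where $A$ is an $SU(2)$-connexion on $V=S\times\C^2$. Define $\sigma(v_1,v_2)=(-\bar v_2,\bar v_1)$. This antilinear map commutes with $SU(2)$ and satisfies
\begin{equation}\label{eq:sigma}
\sigma^2=-1,\qquad \g{\sigma v}{\sigma w}=\overline{\g vw},\qquad \g{v}{\sigma w}=-\det(v,w).
\end{equation}
Write $\psi=\theta^{1,0}=v\,dz$. The first order conditions in \eqref{eq:lift} and \eqref{eq:norm} say that $\theta=\psi+\sigma\psi$. It follows that $\theta^*\wedge\theta=0$, that $\theta\wedge\theta^*=2(\psi\wedge\psi^*)_0$, and that $d_A\theta=(1+\sigma)d_A\psi$. Since $1+\sigma$ is invertible, $\alpha$ is flat exactly when
\begin{equation}\label{eq:vortex}
d_A\psi=0,\qquad R_A+2(\psi\wedge\psi^*)_0=0,
\end{equation}
where $R_A$ is the curvature of $A$. Conversely, a solution with $\psi\ne0$ of type $(1,0)$ gives a flat $\alpha$, and the last column of a frame integrating $\alpha$ satisfies \eqref{eq:lift} and \eqref{eq:norm}. So $\caM$ is the space of such solutions $(\Sigma,A,\psi)$ modulo gauge transformations and isotopy.

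\subsection{Branch points.}
The first equation in \eqref{eq:vortex} makes $\psi$ a holomorphic section of $V\otimes K$. Its zero divisor $B$ is the branch divisor, and $\psi$ generates a line subbundle $L\simeq K^{-1}(B)$ of $V$. By \eqref{eq:toda} the induced metric has curvature
\begin{equation}\label{eq:curv}
-1-|Q|^2s^{-6}=-1-8\|U\|^2\le-1
\end{equation}
away from $B$. The Gauss--Bonnet formula then gives $\deg L=2-2g+\deg B<0$.

For a local holomorphic frame $w$ of $L$ put $\beta=\det(w,\nabla_zw)\,dz$. This defines a smooth section $\beta$ of $KL^{-2}$. If $v=z^kw$ then, by \eqref{eq:sigma},
\[
Q=-\g{f_{zz}}{f_\bz}=-\g{\nabla_zv}{\sigma v}=-z^{2k}\det(w,\nabla_zw).
\]
Since $Q$ is holomorphic, so is $\beta$.

\begin{defn}
A branch point $p$ is \emph{ordinary} if it is a simple zero of $\psi$ and $\beta(p)\neq0$.
\end{defn}

The model for an ordinary branch point is the plane curve $z\mapsto(z^2,z^3)$.

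Away from $B$, the Legendrian frame has $v=se_1$ and
\begin{equation}\label{eq:legframe}
A=\begin{pmatrix}(\partial-\bar\partial)\log s&\bar Qs^{-2}d\bz\\ -Qs^{-2}dz&(\bar\partial-\partial)\log s\end{pmatrix},
\end{equation}
and \eqref{eq:vortex} reduces to \eqref{eq:toda} and $Q_\bz=0$ \cite[\S4]{LM13}. Suppose that a solution of these two equations has $s/|z|$ smooth and positive, and $Q/z^2$ holomorphic, across $z=0$. Then the gauge transformation $\diag(|z|/z,z/|z|)$ makes $A$ and $\psi$ smooth. Such data therefore define a minimal Lagrangian surface with a simple branch point at $z=0$.

\section{The moduli space.}\label{sec:moduli}

For fixed $\Sigma$, \eqref{eq:vortex} is a vortex equation of the kind studied in \cite{BDW}, and its moduli space is constructed as in \cite[\S5]{Hit}. We check that zeros of $\psi$ cause no singularities. Put $n=16g-16$.

At a solution consider the elliptic complex
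\[
\Omega^0(\fsl V)\xrightarrow{D_0}\Omega^{0,1}(\fsl V)\oplus\Omega^{1,0}(V)\xrightarrow{D_1}\Omega^2(V),
\]
\[
D_0u=(\bar\partial_Au,-u\psi),\qquad D_1(a,\eta)=d_A\eta+a\wedge\psi .
\]
Here $D_0$ is the infinitesimal action of complex gauge transformations, and $D_1$ is the linearisation of the first equation in \eqref{eq:vortex}. Identify forms with their coefficients, and give the middle space the norm $\int(|a|^2+2|\eta|^2)\,dx\,dy$. Up to a conformal factor,
\[
-D_0^*(a,\eta)=\nabla_za+2(\eta v^*)_0 .
\]
Since $\dot A=a\,d\bz-a^*dz$, the linearisation of the second equation in \eqref{eq:vortex} says that the Hermitian part of $D_0^*(a,\eta)$ vanishes.

\begin{prop}\label{prop:manifold}
The space $\caM$ is a smooth manifold of dimension $n$, and $\caM^\circ$ is diffeomorphic to $\caE$. The set $\caM\setminus\caM^\circ$ is the image of a manifold of dimension $n-2$ under a smooth map.
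\end{prop}

\begin{proof}
A trace-free endomorphism that kills $\psi$ is a section of $\Hom(V/L,L)=L^2$. As $\deg L<0$, the operator $D_0$ is injective. The operator $D_1$ is surjective. Indeed, a given $2$-form equals $d_A\eta$ near $B$ for some $\eta$, by Dolbeault's lemma. The remainder has the form $a\wedge\psi$, because $\fsl_2(\C)v=\C^2$ for $v\neq0$.

On Hermitian sections $u$, the Hermitian part of $D_0^*D_0u$ is a self-adjoint elliptic operator with quadratic form $\|D_0u\|^2$. It is therefore invertible. By the implicit function theorem in H\"older spaces we obtain the following.
\begin{itemize}
\item[$(*)$] Any pair $(A',\psi')$ close to $(A,\psi)$ with $d_{A'}\psi'=0$ is carried to a solution of \eqref{eq:vortex} by the complex gauge transformation $e^u$, for a unique small Hermitian $u$. This $u$ depends smoothly on the pair.
\end{itemize}
It also follows that the linearisation of the whole system \eqref{eq:vortex} is surjective, even with $\Sigma$ fixed.

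To vary $\Sigma$, fix a space $\caB$ of smooth Beltrami differentials mapping isomorphically to $H^1(\Sigma,K^{-1})$. The structures with $(1,0)$-forms $dz+\mu\,d\bz$, for small $\mu\in\caB$, give a chart on Teichm\"uller space. By the above, the solutions $(\mu,A,\psi)$ form a manifold that submerses onto this chart. The unitary gauge group acts properly, and it acts freely because $SU(2)$ acts freely on $\C^2\setminus0$. By the slice theorem the quotient is a manifold. The tangent space to its fibre over $\Sigma$ is $\ker D_1\cap\ker D_0^*\simeq\ker D_1/\im D_0$. By Riemann--Roch this has complex dimension $(3g-3)+(2g-2)$, so $\dim\caM=n$.

If $B=0$, then $V$ is an extension of $K$ by $K^{-1}$. Sending a surface to the extension class is the bijection $\caM^\circ\to\caE$ of \cite{LM19}. In this case $u\mapsto u\psi$ is a surjective bundle map with kernel $K^{-2}$. Hence the derivative $\ker D_1/\im D_0\to H^1(\Sigma,K^{-2})$ is an isomorphism, and the bijection is a diffeomorphism.

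Finally let $p\in B$. Choose $\eta$ holomorphic near $B$ with any prescribed value at $p$, and solve $D_1(a,\eta)=0$ for $a$. Adding an element of $\im D_0$ does not change $\eta(p)$. So the equation $\psi(p)=0$ cuts out a submanifold of $\caM\times S$ transversally. It has dimension $n+2-4$, and it projects onto $\caM\setminus\caM^\circ$.
\end{proof}

\begin{lem}\label{lem:generic}
A surface with $\deg B=b$ is a limit in $\caM$ of surfaces with exactly $b$ branch points, all of them ordinary.
\end{lem}

\begin{proof}
Near a zero of order $k$, replace $v=z^kw$ by $\prod_i(z-z_i)\,w$, where $z_1,\dots,z_k$ are small and distinct. Interpolate between the two on a fixed annulus, and change $A$ slightly on that annulus to keep $d_A\psi=0$. Applying $(*)$, we reduce to the case where all zeros are simple.

Being ordinary is an open condition. So it suffices to take $p\in B$ with $\beta(p)=0$, and to make $\beta(p)\ne0$ by a small deformation that fixes $\Sigma$ and $B$. Since $\deg KL^{-2}\ge2g$, evaluation at $p$ is a nonzero functional on $H^0(KL^{-2})$. By Serre duality it is given by integration against some $\delta\in\Omega^{0,1}(L^2)\subset\Omega^{0,1}(\fsl V)$ whose Dolbeault class is nonzero. Then $(\delta,0)\in\ker D_1$. It is not in $\im D_0$, for $(\delta,0)=D_0u$ would force $u\in\Omega^0(L^2)$ and $\delta=\bar\partial u$. Hence its orthogonal projection
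\[
(a,\eta)=(\delta,0)+D_0u\in\ker D_0^*
\]
is nonzero.

For small $t\in\C$ apply $e^{tu}$ to the holomorphic pair $(\bar\partial_A+t\delta,\psi)$. The result solves \eqref{eq:vortex} up to $O(|t|^2)$. By $(*)$, a complex gauge transformation $1+tu+O(|t|^2)$ carries this pair to a solution $(A_t,\psi_t)$, and $A_t^{1,0}=A^{1,0}-\bar ta^*+O(|t|^2)$. Undoing the gauge transformation turns $d_{A_t}$ into an $SL(2,\C)$-connexion with $(0,1)$-part $\bar\partial_A+t\delta$ and $(1,0)$-part
\[
\partial_A-\bar ta^*-t\,\partial_Au+O(|t|^2).
\]
The holomorphic bundle $L$ is unchanged, and we may compute $\beta_t\in H^0(KL^{-2})$ from this connexion. By the choice of $\delta$,
\[
\beta_t(p)=\int\delta\wedge(\beta_t-\beta_0)=-\bar t\int\tr(\delta\wedge a^*)-t\int\tr(\delta\wedge\partial_Au)+O(|t|^2).
\]
The coefficient of $\bar t$ is a nonzero multiple of $\g{(\delta,0)}{(a,\eta)}_{L^2}=\|(a,\eta)\|^2$. So $\beta_t(p)\ne0$ for some arbitrarily small $t$.
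\end{proof}

\section{Variations of the holonomy.}\label{sec:variation}

A representation is quasi-Fuchsian exactly when its orbit maps are quasi-isometric embeddings. This condition is open, and the constants can be chosen locally uniformly \cite[Theorems 5.13--5.15]{GuW}.

Let $\rho\in\caQ$. An element of its centraliser fixes the limit set pointwise, so it acts as a scalar on the span of the limit set. This span is $\C^3$, since otherwise $\rho$ would act cocompactly on a complex line and have nonzero Toledo invariant. Thus the centraliser is trivial. By \cite{Gol}, $\caQ$ is a manifold of dimension $n$, with tangent spaces $H^1(\Gamma,\fg)$. In this section we fix $m\in\caM$ with $\chi(m)\in\caQ$, and we let $f$ be its normalised lift.

\subsection{Hamiltonians.}
Define an operator from real functions to $2$-forms by
\[
\caL H=2i(H_{z\bz}-3s^2H)\,dz\wedge d\bz .
\]
Away from $B$ this is $\Delta H-6H$ times the area form, the operator familiar from \cite{Oh}. It remains smooth and elliptic at $B$. On $S$ it is self-adjoint and negative definite, hence invertible.

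\begin{lem}\label{lem:ham}
Let $f_t$ be a smooth family of normalised lifts, with varying complex structure, and put $H=\Im\g{\dot f}{f}$. Then
\begin{equation}\label{eq:dH}
dH=2\Im\g{\dot f}{df},\qquad \caL H=0.
\end{equation}
In particular $dH$ vanishes at the branch points.
\end{lem}

\begin{proof}
The first formula follows by differentiating $\g{df}f=0$ in $t$. By continuity it suffices to prove the second where $s\ne0$. There we write
\begin{equation}\label{eq:fdot}
\dot f=yf_z+y'f_\bz-iHf,
\end{equation}
and the first formula becomes
\begin{equation}\label{eq:Hz}
iH_\bz=(y-\overline{y'})s^2 .
\end{equation}
Let $z=x_1+ix_2$ be a coordinate that is holomorphic at the given time. The function $\det(f_z,f_\bz,f)=\frac i2\det(f_{x_1},f_{x_2},f)$ is real for all $t$, because a change of coordinates multiplies it by a real Jacobian. Using $f_{z\bz}=s^2f$ we find
\[
\det(\dot f_z,f_\bz,f)=(ys^2)_z-iHs^2,\qquad \det(f_z,\dot f_\bz,f)=(y's^2)_\bz-iHs^2 ,
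\]
while $\det(f_z,f_\bz,\dot f)=-iHs^2$. So $(ys^2)_z+(y's^2)_\bz-3iHs^2$ is real. By \eqref{eq:Hz} its imaginary part is $H_{z\bz}-3s^2H$.
\end{proof}

Taking $f_t=e^{tX}f$ with $X\in\fg$, we see that $H_X=\Im\g{Xf}f$ satisfies $\caL H_X=0$ and has a critical point at every branch point.

Let $c:\Gamma\to\fg$ be a cocycle. There is a unique function $H^c$ on $\caD$ with
\begin{equation}\label{eq:Hc}
\caL H^c=0,\qquad H^c(\gamma x)-H^c(x)=H_{c(\gamma)}(\gamma x)\quad(\gamma\in\Gamma).
\end{equation}
To see this, use a partition of unity to find a function satisfying the second condition. Its image under $\caL$ descends to $S$, where $\caL$ is invertible. If $c$ is a coboundary then $H^c=H_X$ for some $X$. So, choosing lifts $p_1,\dots,p_b\in\caD$ of the branch points, we obtain a linear map
\[
\Lambda:H^1(\Gamma,\fg)\to\bigoplus_iT^*_{p_i}\caD,\qquad [c]\mapsto(dH^c(p_i))_i .
\]
For a family $(\rho_t,f_t)$, the function $H$ of Lemma \ref{lem:ham} satisfies \eqref{eq:Hc} with $c=\dot\rho\rho^{-1}$. Hence $H=H^c$, and
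\begin{equation}\label{eq:Lambda}
\Lambda\circ d\chi_m=0 .
\end{equation}

\subsection{The first variation.}
From now on we assume that $m$ has $b\ge0$ branch points, all simple, and we fix a coordinate centred at each.

\begin{lem}\label{lem:kernel}
The kernel of $d\chi_m$ consists of the variations $\dot f=df(Y)$, where $Y=y\partial_z+\bar y\partial_\bz$ is a vector field on $S\setminus B$ such that $y_\bz\in\caB$ and $y-r_i/z$ is smooth at $p_i$ for some $r_i\in\C$. The map $Y\mapsto(r_i)$ is an isomorphism from the kernel to $\C^b$. In particular $\chi$ is a local diffeomorphism at $m$ if $b=0$.
\end{lem}

\begin{proof}
Represent a vector in the kernel by a family $(\rho_t,f_t)$ whose complex structure has first variation $\mu\in\caB$. After conjugating we may assume $\dot\rho=0$. Then $H=H^0=0$. By \eqref{eq:fdot} and \eqref{eq:Hz}, $\dot f=df(Y)$ for a real vector field $Y$ on $S\setminus B$. Differentiating the conformality relation gives
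\[
\g{\dot f_z}{f_\bz}+\g{f_z}{\dot f_\bz}=2\bar\mu s^2 ,
\]
which says that $y_\bz=\mu$. Also $|y|s$ is bounded, and $s$ is comparable to $|z|$ near $p_i$. So $y-r_i/z$ is smooth for some $r_i$.

If all $r_i$ vanish, then $\mu$ is $\bar\partial$-exact, so $\mu=0$. Then $y$ is a holomorphic vector field on $\Sigma$, so $\dot f=0$. The variation is thus an infinitesimal gauge transformation. This proves injectivity.

Conversely, let $(r_i)$ be given. Cut off the fields $r_iz^{-1}\partial_z$ and add a smooth field so that $\mu=y_\bz$ lies in $\caB$. On $S\setminus B$, the Lie derivative of our solution along the $A$-horizontal lift of $Y$ is
\[
(\mu,\ \iota_YR_A,\ d_A(\psi(Y))),
\]
and it solves the linearisation of \eqref{eq:vortex}. It extends smoothly over $B$, because $\psi$ is divisible by $z$ and, by \eqref{eq:vortex}, $R_A$ is divisible by $|z|^2$. It is therefore a tangent vector to $\caM$. The corresponding variation of $\alpha$ is $d\nu+[\alpha,\nu]$, where $\nu$ is the off-diagonal part of $\alpha(Y)$. Since $\nu$ is smooth on $S$, we may take $\dot F=F\nu$. Then $\dot\rho=0$ and $\dot f=df(Y)$.
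\end{proof}

\begin{rem}
These variations are tangent to the surface, so the second variation of area does not detect them. They do change the conformal structure, and they make the surface a degenerate critical point of the energy on Teichm\"uller space. This effect of branch points is known; compare \cite{EM} and \cite[Theorems B and C]{CTW}. For this reason we make no use of the strict stability of branched surfaces asserted in \cite{Lee}.
\end{rem}

\subsection{The second variation.}

\begin{prop}\label{prop:local}
If $m$ has $b$ branch points, all ordinary, then $m$ is isolated in its fibre and $\chi$ has local degree $\pm2^b$ at $m$.
\end{prop}

\begin{proof}
Take a family $(\rho_t,f_t)$ with $\dot\rho_0=0$ and $\dot f_0=df(Y)$, as in Lemma \ref{lem:kernel}. The cocycles $c_t=\dot\rho_t\rho_t^{-1}$ vanish at $t=0$. So $\dot c_0$ is a cocycle for $\rho$, and its class is the second derivative of $[\rho_t]$ in any chart of $\caQ$.

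The Hamiltonians $H_t$ satisfy \eqref{eq:Hc} for each $t$, and $H_0=0$. Differentiating \eqref{eq:Hc} at $t=0$ therefore gives $\dot H_0=H^{\dot c_0}$. Now differentiate the first equation of \eqref{eq:dH}. Since $df(p_i)=0$, we get
\[
d\dot H_0(p_i)=2\Im\g{\dot f}{d\dot f}(p_i).
\]
Put $e=\psi(Y)$, so that $\dot f=F(e+\sigma e)$. By \eqref{eq:sigma},
\[
\Im\g{\dot f}{d\dot f}=\Im\g{e+\sigma e}{d_Ae+\sigma d_Ae}=-2\Im\det(e,d_Ae).
\]
Near $p_i$ write $v=zw$. Then $e=(r_i+zy_1)w$ with $y_1$ smooth, and so $\det(e,d_Ae)=r_i^2\beta$ at $p_i$. We conclude that
\begin{equation}\label{eq:square}
\Lambda[\dot c_0]=\bigl(-4\Im(r_i^2\beta(p_i))\bigr)_{i=1}^b .
\end{equation}
As $\beta(p_i)\neq0$, this is the map $(r_i)\mapsto(r_i^2)$ followed by a real linear isomorphism.

In particular $\Lambda$ is onto. By \eqref{eq:Lambda} and Lemma \ref{lem:kernel} its kernel is exactly $\im d\chi_m$. So we can choose coordinates $(x,r)\in\R^{n-2b}\times\C^b$ centred at $m$, and coordinates centred at $\chi(m)$, in which
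\[
\lim_{t\to0}t^{-2}\chi(t^2x,tr)=(x+q(r),r_1^2,\dots,r_b^2)
\]
locally uniformly, for some quadratic map $q$. The limit vanishes only at the origin and has degree $2^b$. The proposition follows from the homotopy invariance of degree.
\end{proof}

\section{Properness of the holonomy map.}

The following is a version, with varying representation, of the compactness argument of \cite{GW}.

\begin{prop}\label{prop:proper}
The map $\chi:\chi^{-1}(\caQ)\to\caQ$ is proper.
\end{prop}

\begin{proof}
Let $(\Sigma_k,\rho_k,\varphi_k)$ be minimal Lagrangian surfaces with $\rho_k\to\rho\in\caQ$, and let $h_k$ be the hyperbolic metric of $\Sigma_k$. By \eqref{eq:curv} and the Ahlfors--Schwarz lemma, $\varphi_k$ is $1$-Lipschitz for $h_k$. Write $\ell$ for translation length and fix a hyperbolic metric $h_0$. Since the quasi-isometry constants are locally uniform, there is $c>0$ such that, for large $k$,
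\[
\ell_{h_k}(\gamma)\ge\ell_{\rho_k}(\gamma)\ge c\,\ell_{h_0}(\gamma)\qquad(\gamma\in\Gamma).
\]
By Mumford's compactness theorem there are mapping classes $\phi_k$ for which $\phi_k^*h_k$ stays in a compact subset of Teichm\"uller space. The images under $\phi_k$ of a fixed filling system of curves then have bounded $h_k$-length, and so bounded $h_0$-length. Thus only finitely many $\phi_k$ occur. After passing to a subsequence and applying isotopies, $h_k$ converges smoothly.

Fix $x\in\caD$. For each generator $\gamma$ of $\Gamma$, the isometry $\rho_k(\gamma)$ moves $\varphi_k(x)$ a bounded distance. If $\varphi_k(x)$ accumulated at a point of $\partial\CH^2$, that point would be fixed by $\rho(\Gamma)$, which is impossible. So the normalised lifts $f_k$ are locally bounded in $C^1$. By the last equation of \eqref{eq:lift} and elliptic regularity, a subsequence converges smoothly on compact sets. The limit satisfies \eqref{eq:lift} and \eqref{eq:norm}, and its projection is $\rho$-equivariant. It is not constant, because $\rho$ has no fixed point.
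\end{proof}

\section{Representations of the fundamental group.}\label{sec:rep}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Let $\caC'\subset\caC$ be the set of representations that are not the holonomy of any surface with a branch point. By Proposition \ref{prop:proper} it is open. By Proposition \ref{prop:manifold} its complement is the smooth image of a manifold of dimension $n-2$, which generic points and generic paths avoid. So $\caC'$ is dense and connected.

Over $\caC'$ the map $\chi$ is proper and, by Lemma \ref{lem:kernel}, a local diffeomorphism. It is therefore a finite covering, possibly empty. Let $d(\caC)$ be the number of sheets.

Distinct immersions with holonomy $\rho\in\caC$ persist, and stay distinct, for nearby points of $\caC'$. This gives (1). The image of $\chi$ is closed in $\caC$, which gives (2). For (3), Lemma \ref{lem:generic} provides $m\in\chi^{-1}(\caC)$ with $b$ branch points, all ordinary. Points of $\caC'$ near $\chi(m)$ are regular values, and by Proposition \ref{prop:local} they have at least $2^b$ preimages.
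\end{proof}

For the last part of Theorem \ref{thm:main} we need the borderline case of the almost $\R$-Fuchsian condition. The use of the Cauchy--Kovalevskaya theorem below is borrowed from the corresponding problem in $\RH^3$ \cite{NSS}.

\begin{lem}\label{lem:border}
If $m\in\caM^\circ$ has $\|U\|\le\frac12$ everywhere, then $\chi(m)\in\caQ$.
\end{lem}

\begin{proof}
By \eqref{eq:legframe}, the image of a geodesic of the induced metric has curvature $k=2\|U\|\le1$ in $\CH^2$. We claim that $k$ is not identically $1$ on any geodesic segment.

If it were, the gradient of $\|U\|$ would vanish along the segment. The segment would then also be a geodesic of the flat metric $|U|^{2/3}$. Choose a coordinate in which $Q$ is constant and the segment is real. Along the segment $s$ is constant, with vanishing normal derivative. Solutions of \eqref{eq:toda} are real analytic, so by uniqueness in the Cauchy--Kovalevskaya theorem $s$ depends only on $\Im z$. Thus $\|U\|$ is annihilated by a local vector field parallel for the flat metric. Continue this field analytically to a punctured neighbourhood of a zero of $U$. One of its trajectories runs into the zero, and along it $\|U\|$ is a positive constant. This contradiction proves the claim.

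By compactness there is $\delta>0$ with $\int(1-k)\ge\delta$ on every geodesic segment of length one. Along a geodesic, let $\varrho(t)$ be the distance in $\CH^2$ from the initial point, and write $\varrho'=\cos\vartheta$ with $\vartheta\in[0,\pi]$. Hessian comparison gives $\varrho''\ge\sin^2\vartheta-k\sin\vartheta$. So $\vartheta'\le k-\sin\vartheta$ almost everywhere. As $\vartheta(0)=0$, we have $\vartheta\le\pi/2$ throughout, and
\[
\varrho(t)\ge\int_0^t(1-\sin\vartheta)\ge\int_0^t(1-k)\ge\delta(t-1).
\]
Hence $\varphi$ is a quasi-isometric embedding. The Toledo invariant vanishes because $\varphi^*\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho$ be $\R$-Fuchsian and let $(\Sigma,\rho,\varphi)\in\caM$. There is a $\rho$-equivariant harmonic map into the invariant plane $\RH^2$, and by uniqueness of harmonic maps it equals $\varphi$ \cite{Cor}. So $\varphi$ descends to a weakly conformal homotopy equivalence $\Sigma\to\RH^2/\rho(\Gamma)$, which must be a conformal diffeomorphism. Thus $\chi^{-1}[\rho]$ is a single point, and it is unbranched. It follows that $[\rho]\in\caQ_0'$ and $d(\caQ_0)=1$.

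By Theorem \ref{thm:degree}(3), no surface with holonomy in $\caQ_0$ has a branch point. So $\caQ_0'=\caQ_0$, and $\chi$ maps $\caW=\chi^{-1}(\caQ_0)\subset\caM^\circ\simeq\caE$ diffeomorphically onto $\caQ_0$. It commutes with the mapping class group, which acts holomorphically on $\caE$. This proves the first two items.

For the third, fix $\Sigma$, with hyperbolic metric $h$. In $H^1(\Sigma,K^{-2})$ let $\mathcal A$ be the component of the closed set $\{\max\|U\|\le\frac12\}$ that contains $0$. On $\mathcal A$ the induced metric has curvature in $[-3,-1]$, so by the maximum principle it lies between $h/3$ and $h$. Hence the representative $\bar Qs^{-4}$ of $\xi$ is bounded, and $\mathcal A$ is compact. By Lemma \ref{lem:border}, $\mathcal A\subset\caW$. Suppose that $\max\|U\|\le\frac12$ on the whole fibre of $\caW$. Then $\mathcal A$ is a component of that fibre, so it is open as well as compact. This is impossible in a vector space.

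Finally, the component of the $\R$-Fuchsian locus among quasi-Fuchsian representations into $SU(2,1)$ is a connected covering space of $\caQ_0$. The lift of $\rho$ determined by \eqref{eq:norm} is a continuous section, so this covering has one sheet.
\end{proof}

\section{Representations with no minimal Lagrangian surface.}\label{sec:none}

Both parts of Theorem \ref{thm:examples} use a standard fact about broken geodesics.

\begin{lem}\label{lem:broken}
For each $\vartheta>0$ there is $D$ with the following property. Suppose a broken geodesic in $\CH^2$ has all its angles at least $\vartheta$, and all its segments except the first and last have length at least $D$. If its length is $l$, then its endpoints are at least $l/2-D$ apart.
\end{lem}

\begin{proof}
Let the vertices be $x_0,\dots,x_k$, and suppose that the angle at $x_i$ between $x_0$ and $x_{i+1}$ is at least $\vartheta/2$. Comparison with $\RH^2$ gives $d(x_0,x_{i+1})\ge d(x_0,x_i)+d(x_i,x_{i+1})-c(\vartheta)$. If $d(x_i,x_{i+1})$ is large, it also shows that the angle at $x_{i+1}$ between $x_0$ and $x_i$ is at most $\vartheta/2$. So the supposition holds at $x_{i+1}$. Now use induction, with $D\ge2c(\vartheta)$.
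\end{proof}

Our examples are assembled from complex and real totally geodesic pieces, a construction due to Goldman, Kapovich and Leeb \cite{GKL}.

\begin{proof}[Proof of Theorem \ref{thm:examples}(1)]
Cut $S$ along four disjoint curves, which we call seams, into two twice-holed tori $S_+,S_-$ and a connected surface $S_0$ of genus $g-4$ with four boundary curves. Given $l>0$, choose a metric of curvature $-4$ on $S_\pm$ and one of curvature $-1$ on $S_0$, so that all seams are geodesics of length $l$.

Develop $S_0$ into a Lagrangian plane, with holonomy in $SO_0(2,1)$. Develop $S_+$ holomorphically, and $S_-$ antiholomorphically, into a complex line, with holonomy in $SU(1,1)\subset SU(2,1)$. For a pair of pants, the product of the three boundary traces in $SU(1,1)$ is negative. Hence the two boundary traces of $S_\pm$ have the same sign, and we choose the lift to $SU(1,1)$ making them positive. Every boundary holonomy now has eigenvalues $e^l,1,e^{-l}$, and so it is determined by its oriented axis. We can therefore match the developing maps along the lifts of the seams. This gives a representation $\rho_l$ and an equivariant map $P:\caD\to\CH^2$ that is isometric on each piece. The integrals of $P^*\omega$ over $S_+$, $S_0$ and $S_-$ are $\pi$, $0$ and $-\pi$. So the Toledo invariant is zero.

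Along a seam with unit tangent $T$, the conormal of the complex piece is $\pm iT$, while that of the real piece is complex orthogonal to $T$. So the image of a geodesic crossing the seam has a corner of angle at least $\pi/2$. By the collar lemma, the distance between distinct lifts of seams tends to infinity as $l\to0$. Lemma \ref{lem:broken} now shows that $\rho_l\in\caQ$ for small $l$, and that
\begin{equation}\label{eq:cross}
\min\{\ell_{\rho_l}(\gamma):\gamma\text{ essentially crosses a seam}\}\to\infty\quad\text{as }l\to0.
\end{equation}

Suppose that $\rho_l$ has a minimal Lagrangian surface $\varphi$ for a sequence $l\to0$. As before, $\varphi$ is $1$-Lipschitz for the conformal hyperbolic metric $h$. After an isotopy the seams are $h$-geodesics.

We claim that their $h$-lengths tend to zero. By Bers' theorem \cite{Bus}, $(S,h)$ has a pants decomposition whose lengths are bounded in terms of $g$. By \eqref{eq:cross} none of its curves crosses a seam, so the seams are among them. Suppose a seam has length bounded below along a subsequence. Then in each adjacent pair of pants the shortest essential arc from the seam to itself has bounded length. Joining these two arcs along the seam gives a curve of bounded length that essentially crosses it. This contradicts \eqref{eq:cross}, and proves the claim.

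Let $\gamma_1,\gamma_2$ be the seams bounding $S_+$. Busemann functions are, up to a constant factor, K\"ahler potentials for $\omega$. Using one centred at a fixed point of $\rho_l(\gamma_i)$, we get a $\rho_l(\gamma_i)$-invariant $1$-form $\lambda_i$ with $d\lambda_i=\omega$, whose norm is a universal constant $C$. Apply Stokes' theorem to the geodesic homotopy from $\varphi$ to $P$, first on $S_+\times[0,1]$ and then on each $\gamma_i\times[0,1]$. This gives
\[
\pi=\Bigl|\int_{S_+}(P^*\omega-\varphi^*\omega)\Bigr|\le\sum_{i=1}^2\Bigl|\int_{\gamma_i}(P^*\lambda_i-\varphi^*\lambda_i)\Bigr|\le C\sum_{i=1}^2\bigl(l+\ell_h(\gamma_i)\bigr).
\]
The right side tends to zero, a contradiction. So for small $l$ the representation $\rho_l$ has no minimal Lagrangian surface. By Theorem \ref{thm:degree}(2) its component has degree zero.
\end{proof}

\section{Representations with many minimal Lagrangian surfaces.}\label{sec:many}

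By Theorem \ref{thm:degree}(3), it is enough to find a surface with many branch points and quasi-Fuchsian holonomy. We start from a branched cover of $\RH^2$ and add a small cubic differential to separate the sheets. This is in the spirit of the surfaces with knotted vertices of \cite{GLT}.

Fix an even number $b>0$. We shall choose $\eps>0$ small, and then $R$ large. In this section $C$, and the constants implied by $O(\cdot)$, are independent of $\eps$, $R$ and the genus.

Closed hyperbolic surfaces with systole above any given bound exist in every sufficiently large genus $g'$ \cite[Theorem 1.1]{KS}. Take one whose injectivity radius is so large that it contains $b$ disjoint embedded discs of radius $R+2$. Let $\Sigma$ be a double cover branched at their centres. It has genus
\begin{equation}\label{eq:genus}
g=2g'-1+b/2 .
\end{equation}
Let $g_0$ be the pulled back metric, which has cone angle $4\pi$ on the ramification divisor $B$. \emph{In this section norms are taken with respect to $g_0$.} Let $r$ be the distance to $B$, and put $\varpi=\max(1,r^{-1/2})$. The integral of $\varpi$ over any geodesic segment of length one is at most $C$.

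On each component of $\{r<R+2\}$ there is a coordinate $z$ with
\[
|z|^2=\tanh(r/2),\qquad g_0=\frac{16|z|^2|dz|^2}{(1-|z|^4)^2}.
\]
There we put $U_0=z^2dz^3$. Its norm is a positive function of $r$, and it is $O(\varpi e^{-3r})$.

\begin{lem}\label{lem:data}
For small $\eps$ and large $R$ there are $U_1\in H^0(\Sigma,K^3(-2B))$ and $u\in C^\infty(\Sigma)$ with
\[
\|U_1\|\le C\varpi,\qquad \|U_1-U_0\|\le\eps\varpi\ \text{ on }\{r\le R\},\qquad |u|\le C\eps^2,\qquad\|du\|\le C\eps^2\varpi,
\]
such that $e^ug_0$ and $\eps U_1$ are the metric and cubic differential of a minimal Lagrangian surface $\varphi$ with branch divisor $B$.
\end{lem}

\begin{proof}
Cut off $U_0$ between $r=R+1$ and $r=R+2$ to get a smooth section $U_0'$. Then $\|\bar\partial U_0'\|_{L^2}^2=O(e^{-5R})$. The metric that $g_0$ induces on $K^2(-2B)$ is smooth and nondegenerate, and its curvature is a fixed positive multiple of the area form of $g_0$. H\"ormander's estimate \cite{Dem} therefore gives a section $U'$ of $K^3(-2B)$ with $\bar\partial U'=\bar\partial U_0'$ and $\|U'\|_{L^2}^2=O(e^{-5R})$. Put $U_1=U_0'-U'$. The bounds on $U_1$ follow from the mean value inequality on discs of fixed size. We apply it to $U'/U_0$ near $B$, to $U'$ on the rest of $\{r\le R\}$, and to $U_1$ on $\{r\ge R\}$.

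With $\Delta_0$ the Laplacian of $g_0$, equation \eqref{eq:toda} reads
\begin{equation}\label{eq:gauss}
\Delta_0u=2e^u-2+16\eps^2\|U_1\|^2e^{-2u}.
\end{equation}
After multiplication by the area form of $g_0$, all its coefficients are smooth on $\Sigma$. As in \cite[\S5]{LM13} we use sub- and supersolutions. The function $0$ is a supersolution. Fix a smooth function $\zeta(r)$ equal to $r$ for $r\le\frac12$ and constant for $r\ge1$. It is smooth on $\Sigma$, and $\Delta_0r=\coth r\ge1/r$. So for suitable constants the positive function $w=C_1(C_2-\zeta)$ satisfies $-\Delta_0w+w\ge32\|U_1\|^2$. Then $-\eps^2w$ is a subsolution once $\eps^2w\le\frac14$. This gives a solution with $|u|\le C\eps^2$.

By \eqref{eq:gauss}, $\Delta_0u=O(\eps^2)$ on $\{r\ge\frac14\}$, and $u_{z\bz}=O(\eps^2)$ on $\{r\le1\}$. Interior estimates give the bound on $du$. The surface exists by the last paragraph of Section \ref{sec:surfaces}.
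\end{proof}

\begin{prop}\label{prop:qi}
For $\eps$ small and then $R$ large, $\varphi$ is a quasi-isometric embedding.
\end{prop}

\begin{proof}
A shortest path in $(\caD,g_0)$ consists of smooth geodesic segments joined at cone points, where it makes an angle of at least $\pi$ on both sides. We estimate the chord in $\CH^2$ spanned by each segment, and then apply Lemma \ref{lem:broken}.

\smallskip\noindent\textbf{Step 1: a single segment.}
Let $c:[0,l]\to\caD$ be a unit speed geodesic with no cone point in its interior, and put $q(t)=U_1(\dot c,\dot c,\dot c)$. Use the Legendrian frame $F$ for a local coordinate $t+iy$ in which $g_0=(dt^2+dy^2)/\cos^2y$ and $c$ is the real axis. Put
\[
T=(e_1+e_2)/\sqrt2,\qquad E=i(e_1-e_2)/\sqrt2 .
\]
Then $FT,FE$ is an oriented orthonormal tangent frame of the surface, with $FT$ along $c$. By \eqref{eq:legframe}, $\theta(\dot c)=e^{u/2}T$ and
\[
a:=A(\dot c)=\begin{pmatrix}-\frac i2u_y&2\eps\bar qe^{-u}\\ -2\eps qe^{-u}&\frac i2u_y\end{pmatrix}.
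\]
Hence $a=O(\eps\varpi)$ and
\[
aT=-2i\eps\bigl((\Im q)T+(\Re q)E\bigr)+O(\eps^2\varpi).
\]

Put $x=l-t$, and define $Z(x)$ in the unit ball of $\C^2$ by $[F(t)^{-1}f(c(l))]=[Z,1]$. Thus $FZ$ points from $\varphi(c(t))$ towards $\varphi(c(l))$, and $|Z|=\tanh\varrho$, where $\varrho$ is the distance between these points. From $dF=F\alpha$ we obtain
\begin{equation}\label{eq:riccati}
\frac{dZ}{dx}=aZ+e^{u/2}\bigl(T-\g ZTZ\bigr),\qquad Z(0)=0 .
\end{equation}
Write $Z=(\tanh x)T+W$. Then
\[
\frac{dW}{dx}=-(\tanh x)\bigl(W+\g WTT\bigr)+(\tanh x)\,aT+O(\eps^2+\eps\varpi|W|+|W|^2).
\]
Between $x'$ and $x\ge x'$, the linear part multiplies the $E$-component by $\cosh x'/\cosh x$ and the $T$-component by the square of this. Both factors are at most $2e^{x'-x}$. Variation of constants and a continuity argument give $|W|\le C\eps$, uniformly in $l$. Substituting this back, we find
\begin{equation}\label{eq:chord}
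Z(l)=(\tanh l)T-2i\eps\Bigl(T\int_0^lk_2\Im q\,dt+E\int_0^lk_1\Re q\,dt\Bigr)+O(\eps^2),
\end{equation}
where
\[
k_j(t)=\tanh(l-t)\Bigl(\frac{\cosh(l-t)}{\cosh l}\Bigr)^j .
\]
We have $0\le k_j\le2e^{-t}$. If $l\ge2$, then also $k_j\ge1/C$ on $[0,1]$.

Equation \eqref{eq:riccati} also gives $d\varrho/dx=e^{u/2}\Re\g ZT/|Z|$. For small $\eps$ this is at least $\frac12$ when $x\ge1$. So the chord has length at least $(l-1)/2$.

\smallskip\noindent\textbf{Step 2: the angle at a cone point.}
Suppose that $c$ leaves a cone point $p$ along the ray $\arg z=\vartheta$, and that $l\ge2$. As $t\to0$, the frame $FT,FE$ converges to an orthonormal basis $T_\vartheta,E_\vartheta$ of the Lagrangian tangent plane $\Pi\subset f(p)^\perp$. Because the branch point is simple, this basis is obtained from $T_0,E_0$ by a rotation through $2\vartheta$.

For $t\le R$ we have $q=e^{5i\vartheta}\|U_0\|+O(\eps\varpi)$. We may assume $e^{-R}\le\eps$, so the range $t\ge R$ contributes $O(\eps)$ to the integrals in \eqref{eq:chord}. Hence the unit tangent to the chord at $\varphi(p)$ is
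\begin{equation}\label{eq:direction}
T_\vartheta-i\eps\bigl(\kappa_2\sin(5\vartheta)\,T_\vartheta+\kappa_1\cos(5\vartheta)\,E_\vartheta\bigr)+O(\eps^2),
\end{equation}
where $\kappa_1,\kappa_2\in[1/C,C]$ depend on $l$.

Now let two such segments be consecutive parts of a shortest path. Their arguments are $\vartheta$ and $\vartheta+\pi+\tau$, with $|\tau|\le\pi/2$. We compare the two vectors \eqref{eq:direction} using the orthogonal splitting $\Pi\oplus i\Pi$. If $|\tau|\ge\eps$, their components in $\Pi$ differ by $2|\sin\tau|+O(\eps^2)\ge\eps$. If $|\tau|\le\eps$, the two bases of $\Pi$ agree up to $O(\eps)$, while $\sin5\vartheta$ and $\cos5\vartheta$ change sign up to $O(\eps)$. So the components in $i\Pi$ differ by
\[
\eps\bigl|(\kappa_2+\kappa_2')\sin(5\vartheta)\,T_\vartheta+(\kappa_1+\kappa_1')\cos(5\vartheta)\,E_\vartheta\bigr|+O(\eps^2)\ge\eps/C .
\]
In both cases the chords meet at an angle of at least $\eps/C$.

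\smallskip\noindent\textbf{Step 3: conclusion.}
Fix $\eps$ small enough for the above, and let $D$ be the constant of Lemma \ref{lem:broken} for the angle $\eps/C$. Take $R\ge D+1$. Distinct cone points are at least $2R$ apart, so by Step 1 the chords between them have length at least $D$. Given a shortest path, discard its first or last segment if that is shorter than $2$. Each remaining chord is at least a quarter as long as its segment. Lemma \ref{lem:broken} then bounds the distance between the images of the endpoints below by one eighth of the length of the path, minus a constant. Since $\varphi$ is Lipschitz, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(2)]
By Proposition \ref{prop:qi} the holonomy of $\varphi$ is quasi-Fuchsian, and its Toledo invariant vanishes because $\varphi$ is Lagrangian. By Theorem \ref{thm:degree}(3) it lies in a component of degree at least $2^b$. Apply this to two consecutive even numbers $b$ with $2^b\ge N$. By \eqref{eq:genus}, every sufficiently large genus occurs.
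\end{proof}

\end{document}
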